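\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Harmonic measure of explicit dimension greater than two]
{Harmonic measure of explicit dimension greater than two in three-dimensional domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 31B15; Secondary 28A78, 31B25}
\keywords{Harmonic measure, Hausdorff dimension, Bourgain's constant, Wolff snowflake, barrier.}

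\begin{abstract}
We prove that for every \(d\) with \(2<d\leq2.0005\) there is a bounded domain in \(\R^3\) whose harmonic measure has Hausdorff dimension exactly \(d\). In particular, Bourgain's constant satisfies
\[
 b_n\leq0.9995\qquad\text{for all }n\geq3.
\]
Wolff showed that \(b_3<1\), but no numerical bound below one had been proved. Our result settles the Explicit Upper Bound Challenge and the Exact Dimension Challenge of Albert, Badger, and Genschaw.

The proof iterates a single obstacle, a thin slab containing a lattice of half-spheroidal cavities that open through circular apertures. The field of one cavity is elementary, so the gain in each generation reduces to three one-dimensional integrals, which we bound in closed form. The iteration uses only upper barriers and allows copies of the obstacle to overlap. Inserting flat stages then brings the dimension down to the prescribed value.
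\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

The harmonic measure \(\omega_\Omega\) of a bounded domain \(\Omega\subset\R^n\) is the exit distribution of Brownian motion started at an interior point. Its upper and lower Hausdorff dimensions,
\[
 \overline{\dim}\,\omega_\Omega=\inf\{\dim_HE:\omega_\Omega(E)=1\},
 \qquad
 \underline{\dim}\,\omega_\Omega=\inf\{\dim_HE:\omega_\Omega(E)>0\},
\]
do not depend on the starting point. Bourgain's constant is
\[
 b_n=n-\sup_{\Omega\subset\R^n}\overline{\dim}\,\omega_\Omega.
\]
In the plane \(b_2=1\), by the theorems of Makarov \cite{Makarov} and of Jones and Wolff \cite{JonesWolff}. For \(n\geq3\), Bourgain \cite{Bourgain} proved that \(b_n>0\), and Wolff \cite{Wolff} proved that \(b_n<1\) by constructing a snowflake domain in \(\R^3\) whose harmonic measure has dimension greater than two. Bishop \cite{Bishop} conjectured that \(b_n=1/(n-1)\).

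Bourgain's theorem has been made numerical. Badger and Genschaw \cite{BadgerGenschaw} obtained \(b_3\geq10^{-15}\), and Albert, Badger, and Genschaw \cite{ABG} recently improved this to \(b_3\geq10^{-5}\). There has been no corresponding progress on Wolff's theorem, and two of the problems in \cite[Section~2]{ABG} concern this gap. Challenge~2 asks for an explicit number \(w<1\) such that \(b_3\leq w\). Challenge~4 asks for a domain in \(\R^3\) for which \(\overline{\dim}\,\omega_\Omega\) exceeds two and can be computed exactly.

We solve both problems. Theorem~\ref{thm:main} gives, for each \(d\in(2,2.0005]\), a bounded domain \(\Omega\subset\R^3\) with
\[
 \underline{\dim}\,\omega_\Omega=\overline{\dim}\,\omega_\Omega=\dim_H\partial\Omega=d.
\]

The underlying principle is Wolff's. One replaces a flat piece of boundary by a shape on which the density of harmonic measure is smaller in logarithmic mean, and repeats the replacement at smaller scales. The excess of the dimension over two is then the gain per generation divided by the logarithm of the scale ratio. To obtain a number, one needs a shape whose gain can be evaluated, and one needs to know how far apart consecutive scales must be.

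For the first point we use the field of a conducting plane with a circular aperture. It has the form \(|z|u\), where \(u\) is constant on confocal oblate spheroids. Subtracting a constant from \(u\) therefore closes off a half-spheroidal cavity below the aperture without changing the form of the solution. Such cavities can be placed almost in contact with one another, and their interaction is controlled by two classical lattice sums.

For the second point we avoid boundary Harnack and Schauder estimates altogether. Obstacles are only ever added, so the Green function decreases and every upper barrier remains valid at all later stages. Upper barriers overcount harmonic measure slightly. We absorb the overcount by estimating a small positive moment of the density in place of its logarithm. The whole construction then rests on one strict inequality, stated in Theorem~\ref{thm:refinement}. All other constants may be left unspecified.

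\subsection{Related work}

Lewis, Verchota, and Vogel \cite{LVV} extended Wolff's construction so as to control harmonic measure on both sides of the boundary. Their dimensions, like his, are not numerical. Simulations by Grebenkov, Lebedev, Filoche, and Sapoval \cite{GLFS} on a cubical Koch surface suggest that \(b_3\leq0.995\); see the discussion in \cite{ABG}. The logarithmic integral of the density is central to \cite{JonesWolff,Wolff}. Estimating its moments on iterated constructions is standard in the planar multifractal theory; see Carleson and Jones \cite{CarlesonJones} and, for explicit bounds, Beliaev and Smirnov \cite{BeliaevSmirnov}. The aperture field is a classical solution of electrostatics \cite[Section~3.13]{Jackson}.

\subsection{Organization of the paper}

Section~\ref{sec:geometry} fixes notation and describes the aperture field and the obstacle. The results are stated in Section~\ref{sec:main}. In Section~\ref{sec:cell} we estimate the gain in one lattice cell, and in Section~\ref{sec:refinement} we show that it exceeds the losses in one generation. Section~\ref{sec:iteration} carries out the iteration and determines the dimension. Section~\ref{sec:conclusion} comments on the size of the constant.

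\section{Geometric setting}
\label{sec:geometry}

Points of \(\R^3\) are written \(X=(x,z)\in\R^2\times\R\), and \(\mathbb D\) is the open unit disc in \(\R^2\). We fix the numbers
\begin{equation}
\label{eq:constants}
 t=\frac1{100},\qquad
 \eps_0=\frac1{2000},\qquad
 \tau=t\eps_0=5\cdot10^{-6},\qquad
 a=10^{-8},\qquad
 h=\frac52a.
\end{equation}
The letters \(c\) and \(C\) denote positive absolute constants whose values are irrelevant.

\subsection{Capacitary potentials}

Let \(K\subset\R^3\) be compact, let \(\mu_K\) be its capacitary measure, and put
\[
 G_K(X)=1-\int\frac{\dd\mu_K(Y)}{4\pi|X-Y|}.
\]
We use the following classical facts \cite{Landkof}. The function \(G_K\) is subharmonic in \(\R^3\), takes values in \([0,1]\), satisfies \(\Delta G_K=\mu_K\), and vanishes at every regular point of \(K\). It decreases when \(K\) increases.

We call \(K\) \emph{thick up to scale \(R\)} if \(K\cap B(X,s)\) contains a planar disc of radius \(cs\) whenever \(X\in K\) and \(0<s\leq R\). By Wiener's criterion, \(G_K\) then vanishes everywhere on \(K\).

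\begin{lemma}
\label{lem:green}
For every compact set \(K\) and every ball,
\begin{equation}
\label{eq:mass-upper}
 \mu_K(B(X,s))\leq Cs\sup_{B(X,2s)}G_K.
\end{equation}
If \(K\) is thick up to scale \(s\) and \(X\in K\), then
\begin{equation}
\label{eq:mass-lower}
 s\sup_{B(X,8s)}G_K\leq C\mu_K(B(X,16s)).
\end{equation}
\end{lemma}

\begin{proof}
Testing \(\Delta G_K=\mu_K\) against a cutoff gives \eqref{eq:mass-upper}. In \(B(X,16s)\), write \(G_K=H-U\), where \(H\geq G_K\) is harmonic and \(U\) is the Green potential of \(\mu_K\) in that ball. On the disc provided by thickness, \(H=U\). By Fubini's theorem, the mean of \(U\) over this disc is at most \(Cs^{-1}\mu_K(B(X,16s))\). Harnack's inequality for \(H\) gives \eqref{eq:mass-lower}.
\end{proof}

\subsection{The aperture field}

Introduce oblate spheroidal coordinates \(\xi\geq0\) and \(\eta\in[-1,1]\) by
\[
 |x|^2=(1+\xi^2)(1-\eta^2),\qquad z=\xi\eta.
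\]
Off the disc \(\overline{\mathbb D}\times\{0\}=\{\xi=0\}\), define
\begin{equation}
\label{eq:u}
 u=\frac1\pi\Bigl(\frac1\xi-\arctan\frac1\xi\Bigr),
 \qquad\text{so that}\qquad
 \frac{\dd u}{\dd\xi}=-\frac1{\pi\xi^2(1+\xi^2)}.
\end{equation}
The function \(zu=\pi^{-1}\eta(1-\xi\arctan(1/\xi))\) is a spheroidal harmonic. The function \(|z|u\) extends continuously across the disc, and
\begin{equation}
\label{eq:jump}
 \partial_z(|z|u)(x,0^\pm)=\mp\tfrac12,\qquad x\in\mathbb D.
\end{equation}
For fixed \(x\), the coordinate \(\xi\) increases with \(|z|\). Writing \(u(x)=u(x,0)\) for \(|x|>1\), we therefore have
\begin{equation}
\label{eq:vertical}
 u(x,z)\leq u(x).
\end{equation}
Moreover, \(\pi u(x)=f(|x|)\), where
\begin{equation}
\label{eq:f}
 f(\rho)=\frac1{\sqrt{\rho^2-1}}-\arcsin\frac1\rho
 =\int_\rho^\infty\frac{\dd y}{y(y^2-1)^{3/2}}
 =\frac1{3\rho^3}+\frac3{10\rho^5}+\cdots,
\end{equation}
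and all coefficients of the last series are positive.

Put \(\varphi=\arctan\xi\), so that \(\pi u=\cot\varphi+\varphi-\pi/2\). The planar annulus on which \(u\) exceeds its value at \(\xi\) has area \(\pi\xi^2\), and \(\pi\xi^2|\dd u|=\dd\varphi\). The layer-cake formula thus gives
\begin{equation}
\label{eq:layer}
 \int_{|x|>1}\Phi(u(x))\dd x=\int_0^{\pi/2}\Phi'(u)\dd\varphi
\end{equation}
for every non-decreasing \(C^1\) function \(\Phi\) with \(\Phi(0)=0\). In particular, \(\int_{|x|>1}u\dd x=\pi/2\).

We fix
\[
 \xi_0=\tfrac94,\qquad
 \rho_0=\sqrt{1+\xi_0^2}=2.4622\ldots,\qquad
 \varphi_0=\arctan\xi_0=1.15257\ldots,
\]
and denote by \(u_0\) the value of \(u\) at \(\xi_0\). Thus
\begin{equation}
\label{eq:u0}
 \pi u_0=\tfrac49+\varphi_0-\tfrac\pi2=0.026220\ldots.
\end{equation}
The \emph{model cavity} is
\[
 \mathcal C=\{z<0,\ \xi<\xi_0\}\cup(\mathbb D\times\{0\}).
\]
Its \emph{aperture} is \(\mathbb D\times\{0\}\), its \emph{ceiling} is the annulus \(\{z=0,\ 1<|x|<\rho_0\}\), and its \emph{floor} is \(\Sigma=\{z<0,\ \xi=\xi_0\}\). The function \(|z|(u-u_0)\) is positive and harmonic inside the cavity and vanishes on the ceiling and the floor. On \(\Sigma\), its normal derivative and the area element are
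\begin{equation}
\label{eq:floor}
 |z||\nabla u|=\frac{|\eta|}{\pi\xi_0\rho_0\sqrt{\xi_0^2+\eta^2}},
 \qquad
 \dd S=2\pi\rho_0\sqrt{\xi_0^2+\eta^2}\,|\dd\eta|.
\end{equation}

\subsection{Tiles and the obstacle}

Let \(Q=[0,1]^2\) and \(E=[-\frac52,\frac52]^2\). Let \(J\) be the set of \(j\in\mathbb Z^2\) for which the cell \(5aj+aE\) is contained in \([\frac1{250},\frac{249}{250}]^2\). These \emph{occupied cells} form a square of area at least \(0.984\). For \(j\in J\), put
\[
 X_j=(5aj,h),\qquad
 \mathcal C_j=X_j+a\mathcal C,\qquad
 u_j(X)=u\bigl((X-X_j)/a\bigr).
\]
The cavities \(\mathcal C_j\) have disjoint closures because \(\rho_0<5/2\), and their depth is \(9h/10\).

Mark \(2/h\) points on \(\partial Q\times\{0\}\), spaced \(2h\) apart and including the corners. At each of them place the closed upper half-ball of radius \(3h/2\). The \emph{obstacle} \(O\) is the union of these half-balls with
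\[
 (Q\times[0,h])\setminus\bigcup_{j\in J}\mathcal C_j.
\]
It is compact, it is thick up to scale \(10\), and it contains the \emph{solid layer} \(Q\times[0,h/10]\). Each ceiling is a sheet of zero thickness in \(O\). A point of \(Q\times(0,h]\) with \(\dist(x,\partial Q)<h/2\) lies in the interior of one of the half-balls. We have \(O\subset N\subset\mathsf B\), where
\[
 N=[-2h,1+2h]^2\times[0,2h],\qquad
 \mathsf B=[-3h,1+3h]^2\times[0,1].
\]

\begin{definition}
A \emph{tile} is a similarity \(T\) of \(\R^3\), and \(r_T\) denotes its ratio. Its \emph{base} is \(T(\mathsf B\cap\{z=0\})\). A compact set \(K\) has \emph{slope at most \(D\) on \(T\)} if
\[
 G_K(T(x,z))\leq Dr_Tz\qquad\text{for all }(x,z)\in\mathsf B.
\]
\end{definition}

\section{Main results}
\label{sec:main}

The first result describes one generation of the construction and contains all the numerical information.

\begin{theorem}
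\label{thm:refinement}
There are tiles \(T_1,T_2,\ldots\), with ratios \(r_i\leq10^{-13}\) tending to zero, and numbers \(D_i>0\), with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item If \(K\supset O\) has slope at most \(D\) on the identity tile, then it has slope at most \(DD_i\) on \(T_i\).
\item We have \(T_i(N)\subset N\), the \(r_i\)-neighborhood of \(T_i(N)\) is contained in \(\mathsf B\), and the base of \(T_i\) is contained in \(O\).
\item Outside a countable union of segments and circles, every point of \(O\cap\{z>0\}\) is an interior point of \(O\cup\bigcup_iT_i(O)\).
\item With \(t\) and \(\tau\) as in \eqref{eq:constants},
\begin{equation}
\label{eq:pressure}
 \Theta:=\sum_iD_i^{1+t}r_i^{2-\tau}<1,
 \qquad
 \sum_iD_ir_i^{2-2t}<\infty.
\end{equation}
\end{enumerate}
\end{theorem}

The terms of \(\Theta\) can be written as \(D_ir_i^2(D_i/r_i^{\eps_0})^t\). The first factor bounds the harmonic measure near \(T_i\). The inequality \(\Theta<1\) says that, along typical chains of tiles, the slope decays faster than the power \(\eps_0\) of the scale. This leads to the main theorem.

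\begin{theorem}
\label{thm:main}
Let \(2<d\leq2.0005\). There is a bounded domain \(\Omega\subset\R^3\) such that \(\mathcal H^d(\partial\Omega)<\infty\) and
\begin{equation}
\label{eq:local-dimension}
 \liminf_{s\to0}\frac{\log\omega_\Omega(B(X,s))}{\log s}\geq d
 \qquad\text{for \(\omega_\Omega\)-almost every }X.
\end{equation}
Consequently, \(\underline{\dim}\,\omega_\Omega=\overline{\dim}\,\omega_\Omega=\dim_H\partial\Omega=d\).
\end{theorem}

\begin{corollary}
\label{cor:bourgain}
For every \(n\geq3\), Bourgain's constant satisfies \(b_n\leq0.9995\).
\end{corollary}

\begin{proof}
For \(n=3\), take \(d=2.0005\) in Theorem~\ref{thm:main}. Taking products with \(\R\) shows that \(b_{n+1}\leq b_n\); see \cite[Section~1.1]{ABG}.
\end{proof}

\begin{remark}
The tiles in Theorem~\ref{thm:refinement} are explicit. The domain in Theorem~\ref{thm:main} is defined recursively, and the sizes of the tiles used at each stage depend on the Green function of the preceding stage. This dependence is what makes the dimension equal to \(d\) exactly.
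\end{remark}

\section{The periodic cell}
\label{sec:cell}

In this section the aperture has radius one and the lattice is \(5\mathbb Z^2\). The other apertures influence the central cell \(E\) through
\[
 \sigma(x)=\sum_{j\in\mathbb Z^2\setminus\{0\}}u(x-5j).
\]

\subsection{Interaction between apertures}

We use the classical identity \(\sum_{j\neq0}|j|^{-2s}=4\zeta(s)\beta(s)\), where \(\beta\) is Dirichlet's beta function \cite[Chapter~1]{Lattice}. It gives
\[
 Z_3=\sum_{j\neq0}|j|^{-3}=9.03362\ldots,
 \qquad
 Z_5=\sum_{j\neq0}|j|^{-5}=5.09025\ldots.
\]

\begin{lemma}
\label{lem:interaction}
We have
\[
 \sup_{\mathbb D}\sigma\leq u_0-10^{-5},\qquad
 \int_{\mathbb D}\sigma\dd x\geq0.02518,\qquad
 \sup_E\sigma\leq0.0275.
\]
\end{lemma}

\begin{proof}
Identify \(\R^2\) with \(\mathbb C\). Let \(x\in\mathbb D\), \(\rho=5|j|\), and \(q=x/(5j)\). For \(m>0\),
\begin{equation}
\label{eq:binomial}
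 |5j-x|^{-m}=\rho^{-m}\sum_{k,l\geq0}\alpha_k\alpha_lq^k\bar q^l,
\end{equation}
where the \(\alpha_k>0\) are the Taylor coefficients of \((1-q)^{-m/2}\). Averaging over the four rotations of \(x\) by right angles leaves \(\sigma\) unchanged and retains only the terms with \(k\equiv l\pmod4\). By positivity of the coefficients, the average is at most its value at \(q=1/\rho\). In view of \eqref{eq:f},
\[
 \pi\sigma(x)\leq\sum_{j\neq0}A(5|j|),
 \qquad
 A(\rho)=\tfrac14\Bigl(f(\rho-1)+f(\rho+1)+2f\bigl(\sqrt{\rho^2+1}\bigr)\Bigr).
\]
The same expansion shows that \(A(\rho)-1/(3\rho^3)\) is a series in \(\rho^{-5},\rho^{-7},\ldots\) with non-negative coefficients. From
\[
 f(4)<0.0055187,\qquad f(6)<0.0015828,\qquad f(\sqrt{26})<0.0026045,
\]
we get \(A(5)-1/375<0.000411\). Hence
\[
 \pi\sigma(x)\leq\frac{Z_3}{375}+0.000411\,Z_5<0.026183,
\]
and the first assertion follows from \eqref{eq:u0}.

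Averaging \eqref{eq:binomial} over \(\mathbb D\) retains the terms with \(k=l\). The mean of \(f(|5j-x|)\) is therefore at least \(\frac13\rho^{-3}+(\frac38+\frac3{10})\rho^{-5}\). Thus
\[
 \int_{\mathbb D}\sigma\dd x\geq\frac{Z_3}{375}+\frac{0.675\,Z_5}{3125}>0.02518.
\]

For the last assertion we may assume \(x\in[0,\frac52]^2\). The distances from the points of \(5\mathbb Z\) to \([0,\frac52]\) are the numbers \(5k/2\), \(k\geq0\), each occurring once. Since \(\rho^3f(\rho)\) is decreasing and \(f(5/2)<0.02492\),
\[
 \sigma(x)\leq\frac{f(5/2)}\pi\sum_{k\in\mathbb N_0^2\setminus\{0\}}|k|^{-3}
 =\frac{f(5/2)}\pi\Bigl(\frac{Z_3}4+\zeta(3)\Bigr)<0.0275.\qedhere
\]
\end{proof}

\subsection{The gain in one cell}

\begin{proposition}
\label{prop:cell}
For \(t=1/100\),
\begin{equation}
\label{eq:cell}
\begin{aligned}
 \int_{E\setminus\mathbb D}(1+u+\sigma)^{1+t}\dd x
 &+\int_{1<|x|<\rho_0}(u-u_0)^{1+t}\dd x\\
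 &+\int_\Sigma(|z||\nabla u|)^{1+t}\dd S
 \leq25-0.0048.
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Denote the three integrals by \(I_1,I_2,I_3\), and put \(P=\int_{\mathbb D}\sigma\dd x\). Unfolding the lattice sum gives
\[
 \int_{E\setminus\mathbb D}(u+\sigma)\dd x=\frac\pi2-P.
\]
The function \(\Psi(y)=(1+y)^{1+t}-1-(1+t)y\) is non-negative and convex for \(y\geq0\), with \(\Psi'(y)\leq t(1+t)y\). Hence
\[
 \Psi(u+\sigma)\leq\Psi(u)+t(1+t)\sigma(u+\sigma).
\]
We extend the integral of \(\Psi(u)\) to \(\{|x|>1\}\) and apply \eqref{eq:layer} and Lemma~\ref{lem:interaction}. This gives
\begin{equation}
\label{eq:I1}
\begin{aligned}
 I_1&\leq25-\pi+I_0-(1+t)P+0.0275\,t(1+t)\frac\pi2\\
 &\leq25-\pi+I_0-0.02543+0.00044,
\end{aligned}
\end{equation}
where \(I_0=(1+t)\int_0^{\pi/2}(1+u)^t\dd\varphi\).

The Taylor coefficients of \(\varphi\cot\varphi\) of positive even order are negative. On \([0,\pi/2]\) we therefore have
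\[
 \pi\varphi(1+u)
 \leq1+\frac\pi2\varphi+\frac23\varphi^2-\frac{\varphi^4}{45}
 \leq\Bigl(1+\frac45\varphi\Bigr)^2.
\]
The second inequality follows from \(0.029-0.027\varphi+\varphi^3/45>0\), which is immediate on considering \(\varphi\leq1\) and \(\varphi\geq1\) separately. The functions \((1+\frac45\varphi)^{2t}\) and \(\varphi^{-t}\) are oppositely monotone. Chebyshev's integral inequality yields
\begin{equation}
\label{eq:I0}
 I_0\leq\frac\pi2\cdot\frac{1+t}{1-t}\Bigl(\frac2{\pi^2}\Bigr)^t
 \frac{(1+2\pi/5)^{1+2t}-1}{(1+2t)\,2\pi/5}
 <\frac\pi2+0.02101.
\end{equation}

Next, \eqref{eq:layer} gives \(I_2=(1+t)\int_0^{\varphi_0}(u-u_0)^t\dd\varphi\). Put \(\lambda=\varphi_0^2/\xi_0^2=0.26240\ldots\), and consider
\[
 p(\varphi)=\pi\varphi(u-u_0)
 =\varphi\cot\varphi+\varphi^2-\Bigl(\frac\pi2+\pi u_0\Bigr)\varphi.
\]
We have \(p(0)=1\), \(p(\varphi_0)=0\), \(p'(\varphi_0)=-\lambda/\varphi_0\), and \(p'''\leq0\). By the remainder formula for Hermite interpolation, \(p\) lies below the quadratic with these data:
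\[
 p(\varphi_0v)\leq(1-v)\bigl(1-(1-\lambda)v\bigr),\qquad0\leq v\leq1.
\]
We use the Cauchy--Schwarz inequality and \(\int_0^1((1-v)/v)^{2t}\dd v=2\pi t/\sin2\pi t\) to obtain
\begin{equation}
\label{eq:I2}
 I_2\leq\frac{(1+t)\varphi_0}{(\pi\varphi_0)^t}
 \left(\frac{2\pi t}{\sin2\pi t}\cdot
 \frac{1-\lambda^{1+2t}}{(1+2t)(1-\lambda)}\right)^{1/2}
 <\varphi_0-0.00896.
\end{equation}

Finally, \eqref{eq:floor} gives \(|z||\nabla u|\dd S=2\xi_0^{-1}|\eta||\dd\eta|\) and \(|z||\nabla u|\leq|\eta|/(\pi\xi_0^2\rho_0)\). Therefore
\begin{equation}
\label{eq:I3}
 I_3\leq\frac49\cdot\frac2{2+t}\,(\pi\xi_0^2\rho_0)^{-t}<\frac49-0.01813.
\end{equation}
Combining \eqref{eq:I1}--\eqref{eq:I3} with \eqref{eq:u0}, we find that \(I_1+I_2+I_3-25\) is less than
\[
 0.02623+0.02101+0.00044-0.02543-0.00896-0.01813=-0.00484.\qedhere
\]
\end{proof}

\section{Barriers and one-step refinement}
\label{sec:refinement}

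This section proves Theorem~\ref{thm:refinement}. Suppose that \(K\supset O\) has a finite slope bound on the identity tile, and let \(G\) be \(G_K\) divided by this bound. Then \(G\) is non-negative and subharmonic, \(G=0\) on \(O\), and \(G\leq z\) on \(\mathsf B\).

\subsection{Two barriers}

Let \(d_1(x),\ldots,d_4(x)\) be the distances from \(x\in Q\) to the sides of \(Q\), and put
\[
 e(x)=\frac{2h}\pi\sum_{k=1}^4\frac1{d_k(x)}.
\]
On the occupied cells, \(e\leq(2h/\pi)\cdot503<10^{-5}\). Write \(y=z-h\), and let \(\mathcal R\) be the union of \((0,1)^2\times(h,1)\) with all the cavities. On this open set, define
\begin{equation}
\label{eq:barrier}
 V=
 \begin{cases}
 \displaystyle y+\frac{2h}\pi\sum_{k=1}^4\arctan\frac y{d_k}+y\sum_{j\in J}u_j,&y>0,\\[10pt]
 |y|(u_j-u_0),&X\in\mathcal C_j.
 \end{cases}
\end{equation}

\begin{lemma}
\label{lem:barriers}
We have \(G\leq V\) in \(\mathcal R\). If \(Y\) is the center of one of the half-balls, then
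\begin{equation}
\label{eq:bumper}
 G(X)\leq\frac87z\left(1-\frac{(3h/2)^3}{|X-Y|^3}\right)_+
 \qquad\text{for }|X-Y|\leq3h,\ z>0.
\end{equation}
\end{lemma}

\begin{proof}
The function \(V\) is continuous in \(\mathcal R\) and harmonic off the apertures. On the \(j\)th aperture, \eqref{eq:jump} and Lemma~\ref{lem:interaction} give
\[
 \partial_zV\big|_{y=0^+}-\partial_zV\big|_{y=0^-}
 =\Bigl(\frac12+e+\sum_{k\in J\setminus\{j\}}u_k\Bigr)-\Bigl(\frac12+u_0\Bigr)\leq0.
\]
Thus \(V\) is superharmonic. On the lateral boundary above the slab, one of the arctangents equals \(\pi/2\). At height \(z=1\), each of them exceeds \(\pi/8\). In both cases \(V\geq z\geq G\). On the rest of \(\partial\mathcal R\) we have \(G=0\), while \(V\geq0\) throughout. The maximum principle proves the first assertion.

The right-hand side of \eqref{eq:bumper} is harmonic in the upper half-shell \(3h/2<|X-Y|<3h\) and equals \(z\) on its outer hemisphere. Since \(G\) vanishes on the rest of the boundary, the maximum principle applies again.
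\end{proof}

The obstacle has four kinds of \emph{faces}. On each face, let \(\mathcal D\) be the normal derivative of the corresponding barrier.
\begin{itemize}[leftmargin=2em]
\item The \emph{top} consists of the points \((x,h)\) outside the closed apertures with \(x\in[a,1-a]^2\), seen from above. Here \(\mathcal D=1+e+\sum_ju_j\).
\item On the \emph{ceilings}, seen from below, \(\mathcal D=u_j-u_0\).
\item On the \emph{floors}, \(\mathcal D=|y||\nabla u_j|\).
\item On the \emph{hemispheres} bounding the half-balls, \(\mathcal D=\frac{24}7\cdot\frac{2z}{3h}\leq\frac{24}7\).
\end{itemize}
We count each hemisphere in full, including the parts hidden inside \(O\).

\begin{lemma}
\label{lem:integral}
The integrals of \(\mathcal D^{1+t}\) over the top, the ceilings, and the floors have sum at most \(1-1.87\cdot10^{-4}\).
\end{lemma}

\begin{proof}
First omit \(e\) from the formula for \(\mathcal D\) on the top, and also omit \(\sum_ju_j\) outside the occupied cells. By Proposition~\ref{prop:cell}, the resulting sum is at most
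\[
 1-0.984\cdot\frac{0.0048}{25}<1-1.889\cdot10^{-4}.
\]

We now bound the omitted terms. The integral of \(e\) over the top is at most
\[
 \frac{8h}\pi\log\frac1a<1.18\cdot10^{-6}.
\]
The monotonicity of \(\rho^3f(\rho)\) gives \(\int_{|x|>R}u\dd x\leq1/R\) for \(R\geq5/2\). Group the occupied cells into concentric square rings, each containing at most \(4/(5a)\) cells. The integral of \(\sum_ju_j\) outside the occupied cells is then at most
\[
 \frac4{5a}\sum_{0\leq m<1/a}\frac{a^2}{5m+5/2}<4a.
\]

Restoring an omitted quantity \(g\) increases the integrand by at most \((1+t)\mathcal D^tg\). Outside the occupied cells, \(\mathcal D<5\), so \(\mathcal D^t<1.02\). On each occupied cell, \(e\) is constant up to a factor \(1+10^{-4}\). There \(\mathcal D^t\leq1+t(\mathcal D-1)\), whose integral is less than \(1.001\) times the area of the cell. The total increase is thus at most
\[
 1.01\cdot1.02\cdot1.22\cdot10^{-6}<1.3\cdot10^{-6}.\qedhere
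\]
\end{proof}

\subsection{Tiles on the flat faces}

On the top, let \(a\delta\) be the minimum of \(a\) and the distance to the nearest aperture. On a ceiling, let \(a\delta\) be the distance to its two boundary circles. Then
\begin{equation}
\label{eq:log-gradient}
 |\nabla_x\log\mathcal D|\leq\frac{24}{7a\delta}.
\end{equation}
Indeed, \eqref{eq:f} shows that \((\rho-1)^4|f'(\rho)|\) is increasing. For \(0<\delta\leq\rho-1\), this implies
\[
 f(\rho)-f(\rho+\delta)\geq\delta|f'(\rho)|\int_1^2v^{-4}\dd v=\frac7{24}\delta|f'(\rho)|.
\]
This gives the required bound for each \(u_j\) on the top and for \(u_j-u_0\) on the ceiling. For the remaining term on the top, \(|\nabla e|\leq e/a\).

Take the maximal dyadic squares on which \(\delta>0\) and whose side \(r\) is at most \(10^{-6}a\inf\delta\), the infimum being over the square. On the top, keep only those that meet \(\{\dist(x,\partial Q)\geq h/2\}\). By maximality,
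\[
 r\geq10^{-6}a\delta/2.1
\]
at every point of such a square.

To each square assign a tile \(T_i\) that maps \(Q\times\{0\}\) onto it, with \(T_i(\mathsf B)\) on the side from which the face is seen. Let \(D_i\) be the supremum of \(\mathcal D\) over the base of \(T_i\). By Lemma~\ref{lem:barriers}, \eqref{eq:vertical}, and \(\arctan v\leq v\), these tiles satisfy part (i) of Theorem~\ref{thm:refinement}. The base has diameter less than \(1.42\,r\), so \eqref{eq:log-gradient} gives \(D_i\leq(1+5\cdot10^{-6})\mathcal D\) throughout the square. Consequently,
\begin{equation}
\label{eq:flat-sum}
 \sum_{\rm flat}D_i^{1+t}r_i^{2-\tau}
 \leq\Gamma\int_{\rm flat}\mathcal D^{1+t}\delta^{-\tau}\dd S,
\end{equation}
where
\begin{equation}
\label{eq:Gamma}
 \Gamma=(1+5\cdot10^{-6})^{1+t}(2.1\cdot10^{14})^\tau<\exp(1.701\cdot10^{-4}).
\end{equation}

We claim that
\begin{equation}
\label{eq:rim}
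 \int_{\rm flat}\mathcal D^{1+t}(\delta^{-\tau}-1)\dd S\leq\tau.
\end{equation}
We use \(\delta^{-\tau}-1\leq\tau\delta^{-\tau}\log(1/\delta)\) and work in one cell, rescaled to have area \(25\). At \(|x|=1+\delta\),
\[
 u\leq\frac1{\pi\xi}\leq0.23\,\delta^{-1/2}.
\]
Thus \(\mathcal D\leq1.03+0.23\,\delta^{-1/2}\) on the part of the top where \(\delta<1\), and \(\mathcal D\leq0.23\,\delta^{-1/2}\) on the inner half of the ceiling. In both cases \(\mathcal D^t\delta^{-\tau}\leq1.003\,\delta^{-0.006}\). These two parts contribute at most
\[
 1.003\cdot2\pi\tau\int_0^1\bigl(1.03+0.46\,\delta^{-1/2}\bigr)(1+\delta)\,
 \delta^{-0.006}\log\frac1\delta\dd\delta<22\tau.
\]
On the outer half of the ceiling, \(\mathcal D<0.03\), and the contribution is less than \(\tau\). This proves \eqref{eq:rim}.

\subsection{Tiles on the curved faces}

The curved faces carry little mass, so we can cover them by much smaller tiles.

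\begin{lemma}
\label{lem:curved}
Let \(W\in C^2(B(Y,2r))\) satisfy \(W(Y)=0\), \(|\nabla W(Y)|=D>0\), and \(\|\nabla^2W\|\leq10^{-12}D/r\). Let \(T\) be a tile of ratio \(r\) with vertical direction \(\nabla W(Y)\) and with \(T(\frac12,\frac12,10^{-11})=Y\). Then \(W<0\) on the base of \(T\), and
\[
 W_+(T(x,z))\leq Drz\qquad\text{on }\mathsf B.
\]
Every zero of \(W\circ T\) in \(\mathsf B\) satisfies \(0<z<h/10\).
\end{lemma}

\begin{proof}
Taylor's formula gives \(|W(T(x,z))-Dr(z-10^{-11})|\leq2\cdot10^{-12}Dr\) on \(\mathsf B\).
\end{proof}

Rescale a floor by \(1/a\), or a hemisphere by \(2/(3h)\), and center it at the origin. The result is a surface of revolution with principal curvatures at most one. On it, put \(\delta=\min\{1,|x|,|z|\}\). The barrier has the form \(|z|g\), where \(g=u-u_0\) or \(g=\frac87(1-|X|^{-3})\). Within distance \(\delta/100\) of a point of the face, its Hessian is bounded by \(100\,\mathcal D/\delta\), and the rescaled \(G\) is bounded by its positive part.

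Starting from any parallel and moving in both directions, cut the face into zones. Each new zone has meridian length \(l=10^{-15}\delta\), with \(\delta\) evaluated on the parallel already drawn. The zones exhaust the face apart from its pole. Cut each zone by equally spaced meridians into as many pieces as possible of width at least \(l\) along that parallel.

The parallels have geodesic curvature at most \(1/\delta\). Hence each piece projects orthogonally into an open square of side \(r=(1+10^{-10})l\) in the tangent plane at its midpoint, and it has area at least \((1-10^{-10})l^2\). The functions \(\mathcal D\) and \(\delta\) are constant on the piece up to a factor \(1+10^{-10}\).

At the midpoint, take the tile of Lemma~\ref{lem:curved} aligned with this square, and let \(D_i\) be the value of \(\mathcal D\) there. This tile satisfies part (i) of Theorem~\ref{thm:refinement}, its base lies in \(O\), and the piece lies in the interior of its solid layer.

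Returning to the original scale, we obtain
\[
 \sum_{\rm floors}D_i^{1+t}r_i^{2-\tau}
 \leq(1+10^{-9})\int_{\rm floors}\mathcal D^{1+t}(10^{-15}a\delta)^{-\tau}\dd S
 \leq\Gamma\int_{\rm floors}\mathcal D^{1+t}\Bigl(\frac{10^9}\delta\Bigr)^\tau\dd S.
\]
On the floors, \(\mathcal D<1\) and \(\delta\geq\min\{|\eta|,\sqrt{1-\eta^2}\}\). By \eqref{eq:floor}, the measure \(\mathcal D\dd S\) has total mass at most \(4/225\), and the mean of \(1/\delta\) with respect to it is at most \(4\). Jensen's inequality gives
\[
 \int_{\rm floors}\mathcal D^{1+t}\Bigl(\Bigl(\frac{10^9}\delta\Bigr)^\tau-1\Bigr)\dd S
 \leq\frac4{225}\bigl((4\cdot10^9)^\tau-1\bigr)<2\cdot10^{-6}.
\]
Therefore
\begin{equation}
\label{eq:floor-sum}
 \sum_{\rm floors}D_i^{1+t}r_i^{2-\tau}
 \leq\Gamma\Bigl(\int_{\rm floors}\mathcal D^{1+t}\dd S+2\cdot10^{-6}\Bigr).
\end{equation}

The hemispheres have total area \(9\pi h\), and the mean of \(\delta^{-1/2}\) over each is less than \(4\). The same argument gives
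\begin{equation}
\label{eq:sphere-sum}
 \sum_{\rm hemispheres}D_i^{1+t}r_i^{2-\tau}
 \leq1.001\Bigl(\frac{24}7\Bigr)^{1+t}9\pi h<2.5\cdot10^{-6}.
\end{equation}

\subsection{Completion of the refinement}

\begin{proof}[Proof of Theorem~\ref{thm:refinement}]
Take all the tiles constructed above. Their ratios are at most \(10^{-14}\), and only finitely many exceed any given positive number. Part (i) has been verified.

The faces lie in \([-\frac32h,1+\frac32h]^2\times(0,\frac32h]\). Each \(T_i(N)\) lies within \(2r_i\) of a point of a face whose height is at least \(10^5r_i\). The bases lie in \(O\) by construction. This proves (ii).

For (iii), discard the edges of the dyadic squares, the boundary circles of the ceilings, and the poles of the curved faces. The sides of the slab and the untiled strip of its upper surface are interior to the half-balls. Every remaining point of a curved face is interior to the solid layer of a tile. At every remaining point of the top, the upper side is filled by the solid layer of a tile. The lower side is filled either by \(O\) or by the solid layer of a ceiling tile. This proves (iii).

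Finally, Lemma~\ref{lem:integral} and \eqref{eq:flat-sum}--\eqref{eq:sphere-sum} give
\[
 \Theta\leq e^{1.701\cdot10^{-4}}
 \bigl(1-1.87\cdot10^{-4}+5\cdot10^{-6}+2\cdot10^{-6}\bigr)+2.5\cdot10^{-6}
 <1-7\cdot10^{-6}.
\]
The second sum in \eqref{eq:pressure} is bounded by a constant times \(\int\mathcal D\delta^{-2t}\dd S\), taken over all faces. It is finite because \(\mathcal D\leq C\delta^{-1/2}\).
\end{proof}

\section{Iteration and exact dimension}
\label{sec:iteration}

Fix \(\eps\in(0,\eps_0]\) and put \(d=2+\eps\). We first grow the full tree of obstacles on a ball. We then alternate this operation with flat stages.

\subsection{Decorated balls}

Let \(B\) be a closed ball with center \(Y\) and radius \(R\), and let \(0<r\leq10^{-15}R\). Apply Lemma~\ref{lem:curved} to \(W=R(1-R/|X-Y|)\) at the points of a maximal \(r/4\)-separated subset of \(\partial B\). This gives at most \(C(R/r)^2\) \emph{root tiles} of ratio \(r\). Their bases lie in \(B\), and the interiors of their solid layers cover \(\partial B\).

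The \emph{children} of a tile \(T\) are the tiles \(T\circ T_i\). Let \(B^{[r]}\) be the closure of the union of \(B\) and the sets \(T(O)\), where \(T\) ranges over the root tiles and all their descendants. By Theorem~\ref{thm:refinement}(ii), it lies within distance \(r\) of \(B\). A \emph{chain point} is a point of \(\bigcap_kT^k(N)\), where \(T^0\) is a root tile and \(T^{k+1}\) is a child of \(T^k\).

\begin{lemma}
\label{lem:decorated}
The set \(B^{[r]}\) is thick up to scale \(R\). If \(K\supset B^{[r]}\) is compact, then \(\mu_K\)-almost every point of \(B^{[r]}\) is a chain point.
\end{lemma}

\begin{proof}
The children of \(T\) have bases in \(T(O)\) and ratios tending to zero, so they accumulate only on \(T(O)\). It follows that each point of \(B^{[r]}\) lies in \(B\), lies in some \(T(O)\), or is a chain point.

By Theorem~\ref{thm:refinement}(ii)--(iii) and induction on the generation, each \(T(O)\) lies in the interior of \(B^{[r]}\), apart from countably many segments and circles. The ball \(B\) lies in the interior as well. The measure \(\mu_K\) charges neither the interior of \(K\) nor polar sets. This proves the second assertion.

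Now let \(X\in B^{[r]}\) and \(s\leq R\). If \(X\in B\) or \(s\geq10r\), the required disc can be found in \(B\). Otherwise, follow a chain of tiles leading to \(X\) and take its last member \(T\) with \(r_T\geq s/10\). Then \(\dist(X,T(O))\leq s/5\), and the thickness of \(O\) provides the disc.
\end{proof}

\begin{proposition}
\label{prop:maximal}
Let \(K\supset B^{[r]}\) be compact, and suppose that \(G_K\leq DR\) on \(8B\). For \(L\geq4\), let \(A\) be the set of \(X\in B^{[r]}\) for which the estimate
\begin{equation}
\label{eq:good}
 \sup_{B(X,s)}G_K\leq LDr^{-\eps}s^{1+\eps}
\end{equation}
fails for some \(s\in(0,R]\). Then \(\mu_K(A)\leq CL^{-t}DR^2\).
\end{proposition}

\begin{proof}
The maximum principle gives \(G_K\leq2DW_+\) on \(2B\). Hence \(K\) has slope at most \(2D\) on every root tile, and \(G_K\leq2D\dist(\cdot,B)\) on \(8B\). For \(X\in B^{[r]}\),
\begin{equation}
\label{eq:large-scales}
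 \sup_{B(X,s)}G_K\leq4Ds,\qquad r\leq s\leq R.
\end{equation}
Thus \eqref{eq:good} can fail only for \(s<r\).

Consider a chain with \(T^k=T^0\circ T_{i_1}\circ\cdots\circ T_{i_k}\). By Theorem~\ref{thm:refinement}(i), the ratio of \(T^k\) and a bound for the slope on it are
\[
 \varrho_k=r\,r_{i_1}\cdots r_{i_k},
 \qquad
 M_k=2D\,D_{i_1}\cdots D_{i_k}.
\]
Extend the restriction of \(G_K\) to \(T^k(\mathsf B)\) by zero across the base. The extension is subharmonic, and testing its Laplacian against a cutoff gives
\begin{equation}
\label{eq:tile-mass}
 \mu_K\bigl(T^k(N\cap\{z>0\})\bigr)\leq CM_k\varrho_k^2.
\end{equation}
This bound holds regardless of which other obstacles meet \(T^k(N)\).

Let \(X\) be the point of this chain. By Theorem~\ref{thm:refinement}(ii), it belongs to each of the sets in \eqref{eq:tile-mass}, and \(B(X,\varrho_{k+1})\subset T^k(\mathsf B)\). Therefore
\[
 \sup_{B(X,s)}G_K\leq2M_k\varrho_k\Bigl(\frac s{\varrho_{k+2}}\Bigr)^{1+\eps}
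 \qquad\text{for }\varrho_{k+2}<s\leq\varrho_{k+1}.
\]
By \eqref{eq:large-scales}, the bound with \(k=0\) also holds for \(\varrho_1<s\leq r\). If \(X\in A\), there is thus some \(k\geq0\) for which
\[
 \Pi:=\frac{D_{i_1}\cdots D_{i_k}}
 {(r_{i_1}\cdots r_{i_k})^\eps\,(r_{i_{k+1}}r_{i_{k+2}})^{1+\eps}}>\frac L4.
\]
Sum \eqref{eq:tile-mass} over the corresponding tiles of generation \(k+2\), inserting the factor \((4\Pi/L)^t>1\). Since \(t\eps\leq\tau\), Lemma~\ref{lem:decorated} and \eqref{eq:pressure} give
\[
 \mu_K(A)\leq C\Bigl(\frac Rr\Bigr)^2Dr^2L^{-t}
 \Bigl(\sum_iD_ir_i^{2-2t}\Bigr)^2\sum_{k\geq0}\Theta^k
 \leq CL^{-t}DR^2.\qedhere
\]
\end{proof}

\subsection{Construction of the compact set}

We define an increasing sequence of compact sets \(K_m\), writing \(G_m=G_{K_m}\) and \(\mu_m=\mu_{K_m}\). Let \(K_0\) be the closed unit ball and \(R_0=1\). Given \(K_{m-1}\), choose
\[
 0<R_m\leq\min\{R_{m-1}/100,\ 2^{-m^3}\}
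\]
smaller than the ratios of all root tiles used so far. Let \(\mathcal B_m\) be the family of closed balls of radius \(R_m\) centered at a maximal \(R_m/2\)-separated subset of \(\supp\mu_{m-1}\). For \(B\in\mathcal B_m\), put
\begin{equation}
\label{eq:waiting}
 D_B=R_m^{-1}\sup_{8B}G_{m-1}>0,
 \qquad
 r_B=\min\{10^{-15}R_m,\ D_B^{1/\eps}\}.
\end{equation}
Then set
\[
 K_m=K_{m-1}\cup\bigcup_{B\in\mathcal B_m}B^{[r_B]}.
\]
The choice of \(r_B\) keeps the boundary smooth until the scale has caught up with the decay of the slope.

Let \(K\) be the closure of \(\bigcup_mK_m\), and put \(G=G_K\) and \(\mu=\mu_K\). All these sets lie in \(B(0,2)\), so their capacities are bounded. By Lemma~\ref{lem:decorated}, \(K_m\) is thick up to scale \(R_m\). The balls \(16B\), \(B\in\mathcal B_m\), have bounded overlap. Hence \eqref{eq:mass-lower} gives
\begin{equation}
\label{eq:total-weight}
 D_BR_m^2\leq C\mu_{m-1}(16B),
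 \qquad
 \sum_{B\in\mathcal B_m}D_BR_m^2\leq C.
\end{equation}

Near a point of \(K_m\setminus\supp\mu_m\), the function \(G_m\) is harmonic, non-negative, and zero at that point. It therefore vanishes in a neighborhood, and so do \(G\) and all later \(G_k\). Consequently,
\begin{equation}
\label{eq:support}
 \supp\mu_m\subset\bigcup_{B\in\mathcal B_m}\bigl(B^{[r_B]}\setminus B\bigr),
 \qquad
 \supp\mu\subset\{\dist(\cdot,\supp\mu_m)\leq3R_{m+1}\}.
\end{equation}
The second inclusion uses \(2\sum_{k>m}R_k\leq3R_{m+1}\).

\begin{lemma}
\label{lem:upper}
We have \(\mathcal H^d(\supp\mu)<\infty\).
\end{lemma}

\begin{proof}
By \eqref{eq:support} and the choice of \(R_{m+1}\), the set \(\supp\mu\) lies in the union of the \(4r_B\)-neighborhoods of the spheres \(\partial B\), \(B\in\mathcal B_m\). Each neighborhood is covered by \(C(R_m/r_B)^2\) balls of radius \(r_B\). By \eqref{eq:waiting} and \eqref{eq:total-weight},
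\[
 \sum_{B\in\mathcal B_m}\Bigl(\frac{R_m}{r_B}\Bigr)^2r_B^{2+\eps}
 \leq\sum_{B\in\mathcal B_m}D_BR_m^2\leq C.
\]
Let \(m\to\infty\).
\end{proof}

\begin{lemma}
\label{lem:lower}
For \(\mu\)-almost every \(X\), we have \(\mu(B(X,s))\leq s^{d-o(1)}\) as \(s\to0\).
\end{lemma}

\begin{proof}
For \(m\geq2\), apply Proposition~\ref{prop:maximal} to \(K_m\) and each \(B\in\mathcal B_m\), with \(L=2^m\). Let \(A_m\) be the union of the exceptional sets. By \eqref{eq:total-weight}, \(\mu_m(A_m)\leq C2^{-mt}\).

Call \(B'\in\mathcal B_{m+1}\) \emph{bad} if \(16B'\cap\supp\mu_m\subset A_m\). Since \(G\leq G_m\), estimates \eqref{eq:mass-upper} and \eqref{eq:total-weight} give
\[
 \sum_{B'\ {\rm bad}}\mu(4B')
 \leq C\sum_{B'\ {\rm bad}}D_{B'}R_{m+1}^2
 \leq C\mu_m(A_m)\leq C2^{-mt}.
\]
By \eqref{eq:support}, the balls \(4B'\), \(B'\in\mathcal B_{m+1}\), cover \(\supp\mu\). The Borel--Cantelli lemma now shows that, for \(\mu\)-almost every \(X\) and all large \(m\), there is a point
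\[
 Y_m\in\supp\mu_m\setminus A_m
 \qquad\text{with}\qquad
 |X-Y_m|\leq20R_{m+1}.
\]
Fix such an \(X\). Choose \(B\in\mathcal B_m\) with \(Y_m\in B^{[r_B]}\), and put \(\kappa_m=D_Br_B^{-\eps}\geq1\). Then
\begin{equation}
\label{eq:stage}
 \sup_{B(Y_m,s)}G_m\leq2^m\kappa_ms^{1+\eps},\qquad0<s\leq R_m.
\end{equation}

Since \(8B\subset B(Y_{m-1},32R_m)\), the estimate at the preceding stage gives
\[
 D_B\leq C2^m\kappa_{m-1}R_m^\eps.
\]
By \eqref{eq:waiting}, either \(\kappa_m=1\) or \(r_B=10^{-15}R_m\). In both cases \(\kappa_m\leq C2^m\kappa_{m-1}\). Hence \(2^m\kappa_m\leq C_X2^{m^2}\), where \(C_X\) depends on \(X\).

For \(R_{m+1}\leq s\leq R_m/21\), apply \eqref{eq:stage} to the ball \(B(Y_m,21s)\), which contains \(B(X,s)\). For \(R_m/21<s\leq R_m\), apply it at stage \(m-1\) to \(B(Y_{m-1},21R_m)\). After enlarging \(C_X\), we obtain
\[
 \sup_{B(X,s)}G\leq C_X2^{m^2}s^{1+\eps},
 \qquad R_{m+1}\leq s\leq R_m.
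\]
Here \(s\leq2^{-m^3}\), so \(2^{m^2}\leq s^{-1/m}\). The lemma follows from \eqref{eq:mass-upper}.
\end{proof}

\subsection{Passage to a bounded domain}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(U\) be the unbounded component of \(\R^3\setminus K\). Then \(G>0\) in \(U\), and \(G=0\) on the dense subset \(\bigcup_mK_m\) of \(K\). By the minimum principle, \(G\) cannot be harmonic near a point of \(\partial U\). Thus \(\partial U=\supp\mu\).

Write \(X^*=X/|X|^2\), and put
\[
 \Omega=\{X^*:X\in U\}\cup\{0\}.
\]
This is a domain contained in the unit ball. By the Kelvin transform, its Green function with pole at the origin is \(G(X^*)/(4\pi|X|)\). Its harmonic measure is therefore the image of \(\mu\) under inversion, multiplied by a smooth positive function. Inversion is bi-Lipschitz near \(\partial U\), so Lemmas~\ref{lem:upper} and~\ref{lem:lower} give \(\mathcal H^d(\partial\Omega)<\infty\) and \eqref{eq:local-dimension}.

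By the mass distribution principle, \eqref{eq:local-dimension} implies that every set of positive harmonic measure has dimension at least \(d\). Hence
\[
 d\leq\underline{\dim}\,\omega_\Omega\leq\overline{\dim}\,\omega_\Omega
 \leq\dim_H\partial\Omega\leq d.\qedhere
\]
\end{proof}

\section{Concluding remarks}
\label{sec:conclusion}

Challenge~2 of \cite{ABG} also asks, if possible, for a proof of the bound \(b_3\leq0.995\) suggested by simulation. We do not reach that value, nor the bound \(b_3\leq0.9\) that would settle Challenge~3 there. Proposition~\ref{prop:cell} corresponds to a logarithmic gain of about \(0.019\) per generation, while consecutive generations differ in scale by about \(e^{33}\). Most of this separation pays for the half-balls along the edges and for treating the slope as constant on each tile. Sharing edges between adjacent tiles, or allowing variable slopes, should improve the constant. A substantially larger value is likely to need a cavity with a larger gain as well.

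The domains of Theorem~\ref{thm:main} exhibit no dimension drop, although their boundaries have dimension greater than two. This is consistent with Azzam's theorem \cite{Azzam}, which gives a strict drop for uniformly non-flat Ahlfors regular boundaries of dimension at least two. The flat stages prescribed by \eqref{eq:waiting} are not required to have bounded length, and our construction imposes neither of Azzam's hypotheses.

\begin{thebibliography}{99}

\bibitem{ABG}
M.~Albert, M.~Badger, and A.~Genschaw,
\emph{One-ring Bourgain alternative and a 5-decimal bound on the dimension of harmonic measure},
arXiv:2610.28037 (2026).

\bibitem{Azzam}
J.~Azzam,
\emph{Dimension drop for harmonic measure on Ahlfors regular boundaries},
Potential Anal. \textbf{53} (2020).

\bibitem{BadgerGenschaw}
M.~Badger and A.~Genschaw,
\emph{Lower bounds on Bourgain's constant for harmonic measure},
Canad. J. Math. \textbf{76} (2024).

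\bibitem{BeliaevSmirnov}
D.~Beliaev and S.~Smirnov,
\emph{Random conformal snowflakes},
Ann. of Math. (2) \textbf{172} (2010), 597--615.

\bibitem{Bishop}
C.~J. Bishop,
\emph{Some questions concerning harmonic measure},
in Partial Differential Equations with Minimal Smoothness and Applications,
IMA Vol. Math. Appl. \textbf{42}, Springer, 1992, 89--97.

\bibitem{Lattice}
J.~M. Borwein, M.~L. Glasser, R.~C. McPhedran, J.~G. Wan, and I.~J. Zucker,
\emph{Lattice Sums Then and Now},
Cambridge University Press, 2013.

\bibitem{Bourgain}
J.~Bourgain,
\emph{On the Hausdorff dimension of harmonic measure in higher dimension},
Invent. Math. \textbf{87} (1987), 477--483.

\bibitem{CarlesonJones}
L.~Carleson and P.~W. Jones,
\emph{On coefficient problems for univalent functions and conformal dimension},
Duke Math. J. \textbf{66} (1992), 169--206.

\bibitem{GLFS}
D.~S. Grebenkov, A.~A. Lebedev, M.~Filoche, and B.~Sapoval,
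\emph{Multifractal properties of the harmonic measure on Koch boundaries in two and three dimensions},
Phys. Rev. E \textbf{71} (2005), 056121.

\bibitem{Jackson}
J.~D. Jackson,
\emph{Classical Electrodynamics},
3rd ed., Wiley, 1999.

\bibitem{JonesWolff}
P.~W. Jones and T.~H. Wolff,
\emph{Hausdorff dimension of harmonic measures in the plane},
Acta Math. \textbf{161} (1988), 131--144.

\bibitem{Landkof}
N.~S. Landkof,
\emph{Foundations of Modern Potential Theory},
Springer, 1972.

\bibitem{LVV}
J.~L. Lewis, G.~C. Verchota, and A.~L. Vogel,
\emph{Wolff snowflakes},
Pacific J. Math. \textbf{218} (2005), 139--166.

\bibitem{Makarov}
N.~G. Makarov,
\emph{On the distortion of boundary sets under conformal mappings},
Proc. London Math. Soc. (3) \textbf{51} (1985), 369--384.

\bibitem{Wolff}
T.~H. Wolff,
\emph{Counterexamples with harmonic gradients in \(\R^3\)},
in Essays on Fourier Analysis in Honor of Elias M. Stein,
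Princeton University Press, 1995, 321--384.

\end{thebibliography}

\end{document}
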